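\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\LL}{\mathbb L}
\newcommand{\WW}{\mathbb W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fL}{\mathfrak L}
\newcommand{\I}{\mathrm I}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\SL}{\mathrm{SL}}
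\newcommand{\spe}{\mathrm{sp}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}

\begin{document}

\title{Fargues--Scholze parameters and Moy--Prasad types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a tamely ramified reductive group over a non-archimedean local field $F$ of residue characteristic $p$. Chen, DeBacker and Tsai attached to a Moy--Prasad type of depth $r>0$ a conjugacy class of homomorphisms $\I_F^r\to G^\vee$. We prove, for all $F$ and $p$, that this class is the restriction of the Fargues--Scholze parameter of every irreducible representation containing the type. We also show that it is nontrivial for all nondegenerate types if $p$ is not a torsion prime for $G^\vee$, and that for split $G$ this condition is necessary. Thus the Fargues--Scholze correspondence never increases depth, and for split $G$ it preserves depth exactly when $p$ is not a torsion prime for $G^\vee$.
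\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $F$ be a non-archimedean local field of residue characteristic $p$, and let $G$ be a connected reductive $F$-group that splits over a tame extension. Write $\I_F^r$ for the upper numbering filtration of inertia.

To a Moy--Prasad type $(x,X)$ of depth $r>0$, Chen, DeBacker and Tsai \cite{CDT} attach a $G^\vee$-conjugacy class of homomorphisms $\varphi_{x,X}\colon \I_F^r/\I_F^{r+}\to G^\vee$. For an irreducible representation $\pi$ of depth $\rho(\pi)>0$, all nondegenerate types in $\pi$ give the same class, which we call $\varphi^{\res}_\pi$. In positive depth, their main theorem is the existence of $\pi\mapsto\varphi_\pi^{\res}$, together with the nontriviality of $\varphi_\pi^{\res}$ when $\rho(\pi)\in\Z_{(p)}$.

This leaves two questions. Is $\varphi_\pi^{\res}$ part of a Langlands parameter of $\pi$, as conjectured in \cite[\S6.1]{CDT}? And when can it be trivial?

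\subsection*{Statement of the main results}
Fix a prime $\ell\ne p$ and an isomorphism $\mathbb C\cong\bar\Q_\ell$. Let $\varphi_\pi^{\FS}$ be the semisimple parameter that Fargues and Scholze \cite{FS} attach to $\pi$.

\begin{theorem}\label{thm:main}
Let $\pi$ be an irreducible smooth representation of $G(F)$ over $\bar\Q_\ell$ or $\bar\F_\ell$. Suppose $\pi$ contains a Moy--Prasad type $(x,X)$ of depth $r\in\Q_{>0}$, degenerate or not. Then $\varphi_\pi^{\FS}$ is trivial on $\I_F^{r+}$, and its restriction to $\I_F^r$ is $G^\vee$-conjugate to $\varphi_{x,X}$.
\end{theorem}

Let $T$ be a maximal torus of $G$ and $\Delta$ its set of absolute roots. The prime $p$ is a \textbf{torsion prime for $G^\vee$} \cite{St} if $X^*(T)/\Z\Delta$ has $p$-torsion, or if one of the following holds:
\begin{itemize}
\item $p=2$ and $\Delta$ has a factor $C_n$ ($n\ge3$), $D_n$ ($n\geq4$), $E_n$, $F_4$ or $G_2$;
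\item $p=3$ and $\Delta$ has a factor $E_n$ or $F_4$;
\item $p=5$ and $\Delta$ has a factor $E_8$.
\end{itemize}

\begin{theorem}\label{thm:torsion}
\begin{enumerate}
\item If $p$ is not a torsion prime for $G^\vee$, then $\varphi_\pi^{\res}$ is nontrivial for every irreducible complex representation $\pi$ of positive depth.
\item If $G$ is split and $p$ is a torsion prime for $G^\vee$, then $\varphi_\pi^{\res}$ is trivial for some such $\pi$.
\end{enumerate}
\end{theorem}

The depth $\rho(\varphi)$ of a parameter is the least $r\geq 0$ such that $\varphi$ is trivial on $\I_F^{r+}$.

\begin{corollary}\label{cor:depth}
Every irreducible complex representation $\pi$ of $G(F)$ satisfies $\rho(\varphi_\pi^{\FS})\le\rho(\pi)$. Equality holds if $\rho(\pi)\in\Z_{(p)}$, or if $p$ is not a torsion prime for $G^\vee$. For split $G$, equality holds for all $\pi$ if and only if $p$ is not a torsion prime for $G^\vee$.
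\end{corollary}

For example, depth is preserved for every $p$ when $G$ is $\mathrm{SO}_{2n+1}$, $\mathrm{GSp}_4$ or a tame unitary group. It is preserved for $G_2$ exactly when $p\ge3$, and for $E_8$ exactly when $p\ge7$.

\subsection*{Earlier work}
The conjecture is checked in \cite[\S6.3]{CDT} for Kaletha's parameters of non-singular supercuspidal representations. The closest result to ours is due to Cotner and Feng \cite{CF}. When $p$ does not divide the order of the Weyl group, they compute $\varphi_\pi^{\FS}$ on all of inertia for cuspidal $\pi$, and deduce that depth is preserved. Their proof rests on Yu's construction and on modular functoriality. Theorem~\ref{thm:main} sees less of the parameter, but it holds for all $p$ and needs no construction of representations.

For depth zero see \cite{Cot,Fu} and the discussion in \cite[\S1.2]{CF}. Over function fields, $\varphi_\pi^{\FS}$ is the parameter of Genestier--Lafforgue \cite{GL}, by \cite{LH}, and a weak form of depth preservation is proved in \cite{GHS}. Examples with $\rho(\varphi)<\rho(\pi)$ at torsion primes are collected in \cite[\S6.2]{CDT}.

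We prove nothing about the restriction to tame inertia. We also do not treat wildly ramified groups, for which the inequality in Corollary~\ref{cor:depth} fails already for tori.

\subsection*{A description of the proof}
We let the legs of a Hecke operator move in a disc whose radius is dictated by $r$. The fundamental group of this disc detects $\I_F^r$. Over the disc, the Beilinson--Drinfeld Grassmannian specializes to the classical one over $\bar\F_p$, even if $F$ has characteristic zero. On the preimage of the big cell, the type gives an explicit Artin--Schreier subsheaf of the sheaf defined by $\pi$. Its cohomology is a local system on the disc, and this local system computes the excursion operators. It does not depend on $\pi$, and it is unchanged by suitable wild extensions of $F$. So we may replace $\pi$ by a principal series of a split group.

Several ideas are borrowed. Reading ramification from a neighbourhood of the diagonal is due to Abbes and Saito \cite{AS}. Genestier and Lafforgue \cite{GL} study local parameters by specializing shtukas. Degenerations between mixed and equal characteristic Grassmannians were introduced by Bando \cite{Ban}. Lemma~\ref{lem:lisse} is in the spirit of the local constancy of Hecke operators of Nadler and Yun \cite{NY}.

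\subsection*{Structure of this paper}
Section~\ref{sec:notation} recalls the two parameters being compared. Section~\ref{sec:sums} treats the classical Grassmannian, and Section~\ref{sec:disc} transports the result to the disc. In Section~\ref{sec:torsor} we find the Artin--Schreier subsheaf. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Theorem~\ref{thm:torsion} and Corollary~\ref{cor:depth} are proved in Section~\ref{sec:torsion}.

\section{Notation and conventions}\label{sec:notation}

Let $k$ be the residue field of $F$ and $q=|k|$. All valuations extend the one with $\val(F^\times)=\Z$. Fix an additive character $\Lambda_F$ of $F$ that induces a nontrivial character of $k$, and put $\Lambda_E=\Lambda_F\circ\Tr_{E/F}$. A Moy--Prasad type of depth $r$ is a pair $(x,X)$ with $x$ in the building and $X\in\fg^*(F)_{x=-r}$. A representation contains it if it contains the character $\rho_X(g)=\Lambda_F(X(\log g))$ of $G(F)_{x\ge r}$.

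We may move $x$ to a rational point without changing the filtration steps at $r$ and $r+$. This does not change $\varphi_{x,X}$ \cite[\S4.2.2]{CDT}. So we assume $x$ is rational.

\subsection{Adapted extensions}
Call a finite Galois extension $E/F$ \textbf{adapted} if
\begin{itemize}
\item its largest upper ramification break is less than $r$, and $r\in\val(E^\times)$;
\item $G$ splits over the maximal tame subextension $E'$ of $E/F$;
\item $x$ is a special point over $E$.
\end{itemize}
The bound on the breaks is stable under composita, and it is compatible with any divisibility condition on the ramification index \cite[\S\S2.4, 3.3]{CDT}. So adapted extensions exist.

Fix one, with ramification index $e$, uniformizer $\varpi$ and inertia group $\Gamma$. Write $\Tr$ for the sum over $\Gamma$. Put
\[
c=\sum_{1\ne\sigma\in\Gamma}\val(\sigma\varpi/\varpi-1),\qquad s=r-c.
\]
Then $es$ is a positive integer. Number the filtration of $\I_E$ so that $\I_E^d$ corresponds to $E^\times_{\ge d}$. By \cite[\S2]{CDT},
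\begin{equation}\label{eq:ram}
\I_F^r=\I_E^s,\qquad \I_F^{r+}=\I_E^{s+},\qquad \val(\sigma\varpi/\varpi-1)<s\quad(1\neq\sigma\in\Gamma),
\end{equation}
and $\Tr_{E/F}(E_{\ge d})=F_{\ge d+c}$ for all $d$.

Let $\cG$ be the reductive $\cO_E$-model attached to $x$. It is stable under $\Gal(E/F)$. Let $\bar G=\cG\otimes\bar k$, with Lie algebra $\bar\fg$. We have $G(F)_{x\ge d}=G(F)\cap G(E)_{x\ge d}$ for $d>0$, and likewise for $\fg$ \cite[\S1.2]{CDT}. Let $\breve F$ and $\breve E$ be the completed maximal unramified extensions. Computing the trace down to $\breve E'$ in a Chevalley basis gives
\begin{equation}\label{eq:trace}
\Tr\bigl(\fg(\breve E)_{x\ge d}\bigr)\subset\fg(\breve F)_{x\ge d+c}.
\end{equation}

\begin{lemma}\label{lem:log}
There is an $F$-morphism $\log\colon G\to\fg$ that sends $1$ to $0$, has derivative the identity at $1$, and extends to $\cG\to\Lie\cG$.
\end{lemma}

\begin{proof}
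Choose a split maximal torus $T$ of $G_{E'}$ whose apartment contains $x$, and a Chevalley model over $\cO_{E'}$ containing $T$. Let $J$ be its augmentation ideal. A $T$-equivariant splitting of $J\to J/J^2$ defines $L\colon G_{E'}\to\fg_{E'}$. Since $\cG$ is conjugate to the Chevalley model under $T_{\ad}(E)$, the map $L$ sends $\cG$ to $\Lie\cG$. By tameness there is $\theta\in\cO_{E'}$ of trace $1$ to $F$. Take $\log=\sum_{\sigma\in\Gal(E'/F)}\sigma(\theta L)$.
\end{proof}

This map induces the Moy--Prasad isomorphisms. We write $\exp$ for its formal inverse, which is Galois equivariant and has coefficients in $\cO_E$.

\subsection{The restricted parameter}\label{ss:res}
We use two facts about a reductive group over $\bar k$ (\cite{KW}; see \cite[\S4]{CDT} for $p=2$). Every linear form on its Lie algebra kills the nilradical of some Borel subalgebra. The closure of every coadjoint orbit meets the dual Cartan subalgebra in a single Weyl orbit.

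Multiply $X$ by an element of $E$ of valuation $r$ and reduce, to get $\bar X\in\bar\fg^*$. After an unramified enlargement of $E$, there is a Borel subgroup $B=TU$ of $\cG$ such that $\bar X$ kills the Lie algebra of $U$. Let $\theta$ be a character of $T(E)$ with
\begin{equation}\label{eq:theta}
\theta(g)=\Lambda_E(X(\log g))\qquad\text{for }g\in T(E)_{\ge s}.
\end{equation}
Then $\varphi_{x,X}$ is the restriction to $\I_F^r=\I_E^s$ of the parameter $W_E\to T^\vee\subset G^\vee$ of $\theta$. Its conjugacy class is independent of the choices. It is trivial if and only if $\bar X$ is \textbf{unstable}, that is, $0$ lies in the closure of its $\bar G$-orbit \cite[\S\S3--5]{CDT}. We normalize class field theory as in \cite{FS}.

\subsection{The Fargues--Scholze parameter}\label{ss:FS}
We work over $\bar k$, with coefficients in $\LL=\bar\F_\ell$. An irreducible $\pi$ gives a sheaf $\mathcal F_\pi$ on $\Bun_G$, extended by zero from the locus of trivial bundles. The Beilinson--Drinfeld Grassmannian over $(\Div^1_F)^n$ parametrizes modifications of the trivial bundle. Let $h$ be its map to $\Bun_G$.

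A representation $V$ of $(G^\vee\rtimes\Gal(E'/F))^n$ gives a Satake sheaf $\cS_V$ on this Grassmannian. The direct image of $\cS_V\otimes h^*\mathcal F_\pi$ on $(\Div_F^1)^n$ comes from a complex of smooth $W_F^n$-modules \cite[\S IX.2]{FS}. Let $H_V(\pi)$ be its cohomology in degree $0$.

Over a geometric point of the diagonal, $\cS_V$ is a functor of the restriction of $V$ to the diagonal $G^\vee$. So $G^\vee$-invariant maps $\alpha\colon\LL\to V$ and $\beta\colon V\to\LL$ induce $\pi\to H_V(\pi)\to\pi$. By definition \cite[\S\S IX.4, IX.7]{FS}, for $\gamma_i\in W_F$ the operator $\beta\circ(\gamma_i)_i\circ\alpha$ on $\pi$ is the scalar
\begin{equation}\label{eq:exc}
\beta\circ\bigl(\varphi_\pi^{\FS}(\gamma_i)\bigr)_i\circ\alpha .
\end{equation}
We also use that $\varphi^{\FS}$ agrees with class field theory for tori, and is compatible with character twists and parabolic induction \cite[Thm.~I.9.6]{FS}.

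\section{Exponential sums on the affine Grassmannian}\label{sec:sums}

Fix $n\geq 1$ and $A\in\bar\fg^*$. Let $\overline\Gr\to\A^n$ be the classical Beilinson--Drinfeld Grassmannian of $\bar G$ on the $v$-line. Its $R$-points over $(a_i)\in R^n$ are locally classes in $\bar G(R[v,1/P])/\bar G(R[v])$, where $P=\prod_i(v-a_i)$.

The \textbf{big cell} is the open subset where the associated bundle on $\mathbb P^1$ is trivial. A point of the big cell has a unique representative $\Phi$ that is regular at $\infty$ with $\Phi(\infty)=1$. Define $\xi\in\bar\fg$ by $\Phi=1+\xi/v+O(v^{-2})$.

For a function $f$, let $\cL(f)$ be the rank one sheaf given by the $k$-torsor $z^q-z=-f$ and the character $\Lambda_F$. Let $\cL_A$ be the extension by zero of $\cL(A(\xi))$ from the big cell to $\overline\Gr$.

\subsection{Bott--Samelson towers}
For a dominant cocharacter $\mu$, let $s_1\cdots s_l\omega$ be a reduced expression, in the extended affine Weyl group, for the shortest element of the double coset of $\mu$. Here $\omega$ has length zero. The variety
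\[
L^+\bar G\times^{\Iw}P_{s_1}\times^{\Iw}\dots\times^{\Iw}P_{s_l}/\Iw
\]
maps onto the Schubert variety of $\mu$. Because the element is shortest, over the open Schubert cell this map is a fibration in flag varieties of a Levi subgroup.

For $\mu=(\mu_1,\dots,\mu_n)$, let $\bar Z_\mu\to\A^n$ be the twisted product of these varieties, the $i$-th being formed with the loop variable $v-a_i$. It is a tower of fibrations whose fibres are flag varieties of $\bar G$ or $\SL_2$. Locally its points are represented by products
\begin{equation}\label{eq:product}
\gamma=\prod_{i=1}^n h_{i,0}\,\iota_{i,1}(h_{i,1})\cdots\iota_{i,l_i}(h_{i,l_i})\,\omega_i .
\end{equation}
Here $h_{i,0}\in\bar G$, $h_{i,j}\in\SL_2$, and the $\iota_{i,j}$ are the homomorphisms attached to simple affine roots. We keep the name $\cL_A$ for the pullback to $\bar Z_\mu$.

\begin{lemma}\label{lem:lisse}
The direct image of $\cL_A$ under $\bar Z_\mu\to\A^n$ has lisse cohomology sheaves.
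\end{lemma}

\begin{proof}
It suffices to show that its Fourier transform has finite support. Let $\bar Z^\circ$ be the preimage of the big cell, and put $f=A(\xi)+\sum\chi_ia_i$ for $\chi\in\bar k^n$. We find a finite set $\Sigma$ such that $R\Gamma_c(\bar Z^\circ,\cL(f))=0$ whenever $\sum_{i>m}\chi_i\notin\Sigma$ for some $0\le m<n$.

Project to the twisted product of the first $m$ factors, and fix a closed point there. By the Birkhoff decomposition it has a representative $\gamma_\infty\lambda(v)$, with $\gamma_\infty\in\bar G(\bar k[[1/v]])$ and $\lambda$ a cocharacter. Points of the fibre are $\gamma=\gamma_\infty\lambda(v)\gamma'$, where $\gamma'$ runs over the twisted product of the remaining factors. Put $g=\gamma_\infty(\infty)$ and $A'=A\circ\Ad(g)$. We use two kinds of $\mathbb G_a$-action on the fibre.

First let $b$ act by $\gamma'(v)\mapsto\gamma'(v+b)$. This replaces $a_i$ by $a_i-b$ for $i>m$, and replaces $\gamma$ by
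\[
\gamma_\infty(v)\,\lambda(1+b/v)^{-1}\,\gamma_\infty(v+b)^{-1}\,\gamma(v+b).
\]
Translation acts trivially on $\bar k[[1/v]]$ modulo $v^{-2}$. So the big cell is preserved, and $f$ changes by $-b\bigl(A'(d\lambda)+\sum_{i>m}\chi_i\bigr)$.

Next let $\alpha$ be a root with $\langle\alpha,\lambda\rangle=-j<0$, and let $b$ act by $\gamma'\mapsto u_\alpha(bv^{j-1})\gamma'$. This multiplies $\gamma$ on the left by $\gamma_\infty u_\alpha(b/v)\gamma_\infty^{-1}$. The big cell is preserved, and $f$ changes by $bA'(e_\alpha)$.

If an action changes $f$ by a nonzero multiple of $b$, then the fibre of $\bar Z^\circ$ is a product with $\A^1$ on which $f$ is the coordinate. Its cohomology then vanishes. So the fibre contributes only if $A'$ kills all these $e_\alpha$ and $\sum_{i>m}\chi_i=-A'(d\lambda)$.

In that case, contracting by $\lambda$ shows that the restriction of $A'$ to the Levi subalgebra of $\lambda$ lies in the orbit closure of $A$. Evaluation at $d\lambda$ is invariant under the Levi subgroup. Hence $A'(d\lambda)=Y(d\lambda)$ for some $Y$ in the dual Cartan subalgebra and in the orbit closure of $A$. There are finitely many such $Y$, and $d\lambda$ depends only on $\lambda$ modulo $p$. This gives $\Sigma$.
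\end{proof}

\section{A disc of legs}\label{sec:disc}

\subsection{The disc}
Let $C$ be a completed algebraic closure of $\bar k((t))$, with a compatible system of rational powers of $t$. Our test objects are strictly totally disconnected perfectoid spaces $S=\Spa(R,R^+)$ over $C$. Put $\bar R=R^+/R^{\circ\circ}$. Let $\WW_F\subset\WW_E$ be the ramified Witt vectors of $R^+$ for $F$ and $E$. The map $Y_{S,E}\to Y_{S,F}$ of Fargues--Fontaine spaces is Galois with group $\Gamma$. Put
\[
\eta=\varpi/[t^{1/e}],\qquad v=(\eta-1)/[t^s].
\]
For $a\in R^+$, the equation $v=[a]$ is the vanishing of the primitive element $\varpi-[t^{1/e}]-[t^{s+1/e}a]$. This defines maps
\[
\B\longrightarrow\Spd\breve E\longrightarrow\Div^1_E\longrightarrow\Div_F^1 ,
\]
where $\B$ is the perfectoid closed unit disc over $C$. In particular $\Pi=\pi_1(\B,0)$ maps to $\I_E$.

By \eqref{eq:ram}, the locus $|v|\le1$ is disjoint from its translates under $\Gamma$ and Frobenius. So the Grassmannians of $(F,G)$ and of $(E,G_E)$ have the same pullback $\Gr$ to $\B^n$. Their Satake sheaves agree there as well, as in the discussion of Weil restriction in \cite[\S IX.6]{FS}. Let $Z_\mu\to\Gr$ be the Bott--Samelson tower formed with $B_{\mathrm{dR}}^+$-loop groups \cite[\S VI.5]{FS}.

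\subsection{Specialization}
Let $y\in\Gr(S)$ lie over $(a_i)$, and put $P=\prod_i(v-[a_i])$. Regard $v$ as an indeterminate. A \textbf{lift} of $y$ is an element $\gamma\in\cG(\WW_E[v,1/P])$ that represents $y$ after the substitution $v=(\eta-1)/[t^s]$. It has a reduction $\bar\gamma\in\bar G(\bar R[v,1/P])$.

\begin{lemma}\label{lem:lift}
Every $S$-point of $Z_\mu$ has a lift of the form \eqref{eq:product}, and every point of $\Gr$ has a lift after a v-cover. The class of $\bar\gamma$ in $\bar Z_\mu(\bar R)$, respectively $\overline\Gr(\bar R)$, is independent of the lift.
\end{lemma}

\begin{proof}
Let $R_i^\sharp$ be the untilt at the $i$-th leg. Each step of the tower asks for an $R_i^\sharp$-point of a flag variety of $\cG$ or $\SL_2$. Since $S$ is totally disconnected, this point comes from an $R_i^{\sharp+}$-point of the group. That lifts to $\WW_E$ by smoothness. The $Z_\mu$ cover $\Gr$, so the first assertion follows.

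Let $\cO$ be the subring of $\WW_E[1/[t]]$ generated by $\WW_E$ and $(\eta-1)/[t^s]$. Then
\[
\cO=\WW_E[v]/(\varpi-[t^{1/e}]-[t^{s+1/e}]v),
\]
so $\cO$ maps to $\bar R[v]$. Each $v-[a_i]$ is a nonzerodivisor in $\cO$, with quotient $R_i^{\sharp+}\subset R_i^\sharp$. Hence $\cO/P^j\to B^+_{\mathrm{dR}}/P^j$ is injective for all $j$. Therefore an element of $\cO[1/P]$ whose image lies in $B_{\mathrm{dR}}^+$ belongs to $\cO$.

It follows that two lifts of $y$ differ by an element of $\cG(\cO)$, and their reductions differ by an element of $\bar G(\bar R[v])$. For $Z_\mu$, apply this to each partial product in \eqref{eq:product}. The Iwahori conditions can be tested in $R_i^{\sharp+}\subset R_i^\sharp$.
\end{proof}

An \'etale $\bar R$-scheme lifts uniquely to an \'etale formal $R^+$-scheme, whose generic fibre is \'etale over $S$. Separated \'etale maps descend along v-covers \cite[\S\S9--10]{Sch}. So Lemma~\ref{lem:lift} gives compatible morphisms of \'etale sites, all denoted $\spe$. They go from $\B^n$ to $\A^n$, from each stage of $Z_\mu$ to the same stage of $\bar Z_\mu$, and from bounded parts of $\Gr$ to $\overline\Gr$. Let $N\subset\Gr$ be the open subset lying over the big cell.

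\begin{proposition}\label{prop:lc}
Let $V$ be a representation of $(G^\vee)^n$. The direct image $M_V$ of $\cS_V\otimes\spe^*\cL_A$ on $\B^n$ has locally constant cohomology sheaves of finite rank.
\end{proposition}

\begin{proof}
\emph{Step 1: the towers.} We claim that $\spe^*$ commutes with direct image of constructible complexes $K$ along each step of the tower. Check this at a geometric point $\Spa(C',C'^+)$ of the lower stage. Then $\bar R$ is a strictly henselian valuation ring. The fibre is the generic fibre of a flag scheme $\mathfrak F$ over $C'^{\sharp+}$, and $\spe$ is the usual specialization to $\mathfrak F_{\bar R}$. By proper base change, it suffices to show that $K\to R\spe_*\spe^*K$ is an isomorphism on $\mathfrak F_{\bar R}$.

For constant $K$ this follows from smooth base change and the comparison of formal and algebraic nearby cycles \cite[Thm.~3.5.13]{Hub}. The functor $R\spe_*$ commutes with restriction to locally closed subschemes of the special fibre \cite[Cor.~3.5.11]{Hub}. So the general case follows by stratifying. The claim and Lemma~\ref{lem:lisse} show that the direct image of $\spe^*\cL_A$ from $Z_\mu$ has locally constant cohomology.

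\emph{Step 2: d\'evissage.} We may assume $V$ is irreducible, hence an external tensor product. Then $\cS_V$ is the direct image of a twisted product on the convolution Grassmannian. That space is stratified by the twisted products $j_\mu$ of Schubert cells. For a complex $K$ on it, let $M(K)$ be the direct image of $K\otimes\spe^*\cL_A$ on $\B^n$.

Consider a twisted product of universally locally acyclic complexes on the local Hecke stack. On each stratum, its cohomology sheaves are pulled back from finite rank local systems on $\B^n$ \cite[\S VI.6]{FS}. So it is enough to prove that $M_\mu=M(j_{\mu!}\LL)$ has locally constant cohomology of finite rank. We use induction on $\mu$.

The direct image $K$ of the constant sheaf on $Z_\mu$ is also such a twisted product. By Step 1 and induction, $M(j_{\mu!}j_\mu^*K)$ has locally constant cohomology. Over the stratum, $Z_\mu$ is a fibration in flag varieties. So there is a triangle
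\[
M_\mu\longrightarrow M(j_{\mu!}j_\mu^*K)\longrightarrow M',
\]
where $M'$ has a finite filtration with graded pieces $M_\mu\otimes\mathcal E_i[-i]$, for local systems $\mathcal E_i$ and $i\ge2$.

Suppose $M_\mu$ has locally constant cohomology in degrees $<d$, as it does for $d\ll0$. By descending induction on $i$, the quotient of $M'$ made from the pieces of index $\ge i$ has locally constant cohomology in degrees $\le d+i-2$. So $M'$ has this property in degrees $\le d$. The long exact sequence then gives it for $H^d(M_\mu)$.
\end{proof}

\section{Modifications in the big cell}\label{sec:torsor}

For $A\in\bar\fg^*$ defined over $k_E$, define a character of $G(E)_{x\ge s}$ by
\[
\rho_A(g)=\Lambda_F\bigl(\Tr_{k_E/k}A(\varpi^{-es}\log g)\bigr).
\]
From now on we attach to $X$ the functional
\[
A(Z)=X\bigl(\Tr(\varpi^{es}Z)\bigr)\in\bar k,
\]
which is well defined by \eqref{eq:trace}. For this $A$ we have $\rho_A(g)=\Lambda_E(X(\log g))$.

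\begin{proposition}\label{prop:torsor}
Over $N$, the modified $G$-bundle on the Fargues--Fontaine curve of $F$ is v-locally trivial. Its $G(F)$-torsor $\cP$ of trivializations has a reduction to $G(F)_{x\ge r}$, and the rank one sheaf that this reduction attaches to $\rho_X$ is $\spe^*\cL_A|_N$.

The same holds for the curve of $E$, the group $G(E)_{x\ge s}$ and the character $\rho_A$, for any $A$ defined over $k_E$.
\end{proposition}

\subsection{Sizes}
Fix $S$ and put $Y=Y_{S,F}$. Normalize the valuation at each rank one point of $Y$ to extend that of $F$, and put $\tau=\val[t]$. Then $\tau\circ\Fr=q\tau$.

A $\fg$-valued function has \textbf{size} $\ge\kappa$ if at each rank one point it has valuation $\ge\kappa$ with respect to $\Lie\cG$. For $G$-valued functions and $\kappa>0$ we use the congruence subgroups of $\cG$. Size $>\kappa$ means size $\ge\kappa'$ for some $\kappa'>\kappa$. Since $\cG$ is Galois stable, size makes sense on $Y$ and is invariant under $\Fr$.

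On functions of positive size, $\log$ and $\exp$ are inverse bijections that preserve size and commute with $\Fr$. If $Z,Z'$ have sizes $\ge\kappa,\kappa'$, then $\log(\exp Z\exp Z')-Z-Z'$ has size $\ge\kappa+\kappa'$.

Put $\fL=\Lie\cG\otimes_{\cO_E}\WW_E$ and $\fL_F(d)=\fg(F)_{x\ge d}\otimes_{\cO_F}\WW_F$. Elements of $\fL_F(d)$ have size $\ge d$. By \eqref{eq:trace}, $\Tr(\varpi^i\fL)\subset\fL_F(c+i/e)$.

Using \eqref{eq:ram}, choose a rational $\delta>0$ such that $b=s-\delta$ is positive and exceeds $\val(\sigma\varpi/\varpi-1)$ for all $1\ne\sigma\in\Gamma$. Put
\[
u=[t^\delta]v=(\eta-1)/[t^b].
\]
The disc $D=\{|u|\le1\}$ lies in $\{\tau=1\}$ and is disjoint from its $\Gamma$-translates. So we may regard it as a subset of $Y$. Let $\partial D=\{|u|=1\}$. Let $\Omega\subset Y$ be the complement of the Frobenius translates of $D\smallsetminus\partial D$. Finally fix a rational $\tau_0$ with $1<\tau_0<q$, and let $\mathfrak c$ be the circle $\tau=\tau_0$.

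The $[t]$-adic completion of $\WW_E[u^{\pm1}]$ gives a ring of definition for $\partial D$, with reduction $(R^+/t^{1/e})[u^{\pm1}]$. Its norm is therefore power multiplicative, and equals the spectral norm. So a $\fg$-valued function of size $>\kappa$ on $\partial D$ can be written as
\begin{equation}\label{eq:laurent}
h=[t^\kappa]\sum_{j\in\Z}h_ju^j,\qquad h_j\in\fL,\quad h_j\to0\ \ [t]\text{-adically}.
\end{equation}

\subsection{The additive problem}

\begin{lemma}\label{lem:additive}
Let $\kappa\in\Q_{>0}$ and let $h$ be as in \eqref{eq:laurent}. There is a $\Fr$-invariant $\fg$-valued function $g$ on $\Omega$ such that
\begin{enumerate}
\item $g$ has size $\ge\kappa$ on $\Omega$, and size $\ge\kappa+r-\delta$ on $\mathfrak c$;
\item $h-g$ extends to $D$, with size $\ge\kappa$.
\end{enumerate}
If $h=\xi/v$ with $\xi\in\fL$, so that $\kappa=\delta$, we can arrange that $g-f$ has size $>r$ on $\mathfrak c$ for some $f\in\fL_F(r)$ satisfying
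\begin{equation}\label{eq:AS}
\Fr(f)-f=-\Tr(\varpi^{es}\xi).
\end{equation}
\end{lemma}

\begin{proof}
The terms with $j\ge0$ already extend to $D$, so assume only $j<0$ occur. Then $h$ converges on $\{|u|\ge1\}\subset Y_{S,E}$, and $H=\Tr h$ is a function on $Y$ outside $D\smallsetminus\partial D$. Put
\[
\kappa'=\kappa+b+c=\kappa+r-\delta,\qquad y_i=\kappa+b-i/e .
\]
We have $u^{-1}=-[t^b]\sum_{i\ge0}\eta^i$ on $\tau<1$, and $u^{-1}=[t^b]\sum_{i<0}\eta^i$ on $\tau>1$. Hence
\[
H=\sum_i[t^{y_i}]H_i,\qquad H_i\in\fL_F(\kappa'-y_i),
\]
where $i\ge0$ on $\tau<1$, and $i<0$ on $\tau>1$. The $i$-th term has size $\ge\kappa'+(\tau-1)y_i$. In particular $H$ has size $\ge\kappa'+(\tau-1)b$ on $\tau>1$. So $\sum_{j\ge0}\Fr^jH$ converges on $\Omega$.

For $i\ge0$ we solve
\[
\Fr(f_i)-f_i=[t^{y_i}]H_i,\qquad f_i\in[t^{\max(y_i,\,y_i/q)}]\,\fL_F(\kappa'-y_i).
\]
If $y_i>0$, use the geometric series. If $y_i\le0$, we need $\Fr-[t^d]$ to be surjective on $\WW_F$ for $d\ge0$. This can be checked modulo a uniformizer of $F$. There it holds because $R$ has no nonsplit finite \'etale covers and $R^+$ is integrally closed.

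The function $f_i$ has size $\ge\kappa'+\tau\max(y_i,y_i/q)-y_i$. So $\sum_i f_i$ converges on $\tau<q$, and has size $\ge\kappa'$ on $1\le\tau<q$. Put
\[
g=\sum_{i\ge0}f_i+\sum_{j\ge0}\Fr^jH\qquad\text{on }\Omega\cap\{\tau<q\}.
\]
Then $\Fr(g)=g$ on $\Omega\cap\{\tau<1\}$, so $g$ extends to an invariant function on $\Omega$.

On $\Omega\cap\{\tau=1\}$, every $\sigma h$ has size $\ge\kappa$. With the estimates above, this proves (1) on the fundamental domain $1\le\tau<q$. For (2), observe that
\[
g-h=\sum_i f_i+\sum_{j\ge1}\Fr^jH+\sum_{\sigma\ne1}\sigma h,
\]
and that each term is regular on $D$ with size $\ge\kappa$.

If $h=\xi/v$, then $\kappa'=r$, $y_i=s-i/e$, and $H_i=-\Tr(\varpi^i\xi)$ for $i\geq0$. On $\mathfrak c$, all terms of $g$ other than $f_{es}$ have size $>r$, uniformly. Take $f=f_{es}$.
\end{proof}

\subsection{A proof of Proposition~\ref{prop:torsor}}
Let $y\in N(S)$ have a lift. The big cell is open, and the kernel of $\WW_E\to\bar R$ lies in the Jacobson radical. So the lift lies in the big cell over $\WW_E$. We may therefore take it to be an element $\Phi$ regular at $v=\infty$ with $\Phi(\infty)=1$. Write $\Phi=1+\xi/v+O(v^{-2})$ with $\xi\in\fL$. On $\partial D$, the function $\log\Phi-\xi/v$ has size $\ge2\delta$.

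Put $\Phi_1=\Phi$ and $\kappa_j=(3/2)^{j-1}\delta$. Inductively, apply Lemma~\ref{lem:additive} with $\kappa=\kappa_j$ to
\[
h^{(1)}=\xi/v,\qquad h^{(j)}=\log\Phi_j\quad(j\ge2).
\]
Call the result $g_j$, and set
\[
k_j=h^{(j)}-g_j,\qquad \Phi_{j+1}=\exp(g_j)^{-1}\,\Phi_j\,\exp(k_j)^{-1}.
\]
Then $\Phi_{j+1}$ has size $\ge2\kappa_j>\kappa_{j+1}$ on $\partial D$, so the induction continues. In the limit,
\[
\Phi=g\cdot(\cdots\exp k_2\exp k_1),\qquad g=\exp g_1\exp g_2\cdots .
\]
The factor in parentheses is regular on $D$, and $g$ is $\Fr$-invariant on $\Omega$. Thus $g$ extends meromorphically to $Y$, with poles only at the translates of the legs, and $g\in\Phi\,G(B^+_{\mathrm{dR}})$. This says that $g\in\cP(S)$.

For $j\ge2$, the function $g_j$ has size $>r$ on $\mathfrak c$. So $\log g-f$ has size $>r$ on $\mathfrak c$, with $f$ as in \eqref{eq:AS}.

Let $\cP_0\subset\cP$ consist of the trivializations of size $\ge r$ on $\mathfrak c$. This condition does not involve the lift, and it holds for $g$. Since $G(F)\cap G(E)_{x\ge r}=G(F)_{x\ge r}$, the sheaf $\cP_0$ is a $G(F)_{x\ge r}$-torsor.

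Consider classes $\bar f\in\fg(F)_{x=r}\otimes_k\bar R$ that satisfy the reduction of \eqref{eq:AS}. That reduced equation depends only on $y$, by Lemma~\ref{lem:lift}. We claim that for each $g'\in\cP_0(S)$ there is exactly one such class whose lifts to $\fL_F(r)$ agree with $\log g'$ on $\mathfrak c$ up to size $>r$.

For existence, write $g'=g\gamma$ and take the class of $f+\log\gamma$. For uniqueness, two solutions differ by a locally constant function with values in $\fg(F)_{x=r}$, and such a function has lifts of size $>r$ only if it is zero.

So $g'\mapsto X(\bar f)$ is a canonical map from $\cP_0$ to the pullback under $\spe$ of the torsor $z^q-z=-A(\xi)$. It is equivariant for $X\circ\log\colon G(F)_{x\ge r}\to k$. This proves the first assertion.

For the second, run the same argument with base field $E$. Then $\Gamma=1$, $c=0$, and $r$ and $q$ become $s$ and $q_E$. We obtain the torsor $z^{q_E}-z=-A(\xi)$. Its pushout along $\Tr_{k_E/k}$ is $z^q-z=-A(\xi)$. \qed

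\section{A proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Excursion operators on the disc}
By Proposition~\ref{prop:lc}, the group $\Pi^n$ acts on the stalk $H^0(M_V)_0$. Invariant maps $\alpha,\beta$ as in \S\ref{ss:FS} induce $\LL\to H^0(M_V)_0\to\LL$. For $\gamma_i\in\Pi$, let $m_A(V,\alpha,\beta,(\gamma_i))\in\LL$ be the composite $\beta\circ(\gamma_i)_i\circ\alpha$.

\begin{proposition}\label{prop:scalar}
Let $\pi$ be an irreducible $\LL$-representation, either of $G(F)$ containing $\rho_X$, or of $G(E)$ containing $\rho_A$. For $\gamma_i\in\Pi$, the scalar \eqref{eq:exc} equals $m_A(V,\alpha,\beta,(\gamma_i))$.
\end{proposition}

\begin{proof}
Choose a nonzero vector in $\pi$ that transforms by the given character. By Proposition~\ref{prop:torsor} it defines a map $\spe^*\cL_A\to h^*\mathcal F_\pi$ on $\Gr$. Tensor with $\cS_V$ and push forward to $\B^n$. We get a $\Pi^n$-equivariant map $H^0(M_V)_0\to H_V(\pi)$ that is compatible with $\alpha$ and $\beta$. For trivial $V$ it is an injection $\LL\to\pi$. So $\beta\circ(\gamma_i)_i\circ\alpha$ acts on this line in $\pi$ by $m_A$.
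\end{proof}

\begin{lemma}\label{lem:detect}
A character $W_E\to\LL^\times$ that is trivial on $\I_E^{s+}$ but not on $\I_E^s$ is nontrivial on $\Pi$.
\end{lemma}

\begin{proof}
The corresponding character of $E^\times$ restricts on $E^\times_{\ge s}$ to $\rho_A$ for some $A\ne0$. Apply Proposition~\ref{prop:scalar} to $\mathbb G_m$, with $n=2$ and $V=\mathrm{std}\boxtimes\mathrm{std}^{-1}$. The sheaf $\cS_V$ is supported on the section $\Phi=((v-[a_1])/(v-[a_2]))^{\pm1}$. Hence $M_V=\spe^*\cL(\pm A(a_1-a_2))$.

This sheaf is nonconstant on $\B\times\{0\}$, because the Artin--Schreier cover of $\B$ has connected reduction. So \eqref{eq:exc} differs from $1$ at some $(\gamma,1)$.
\end{proof}

\subsection{Coefficients in $\bar\F_\ell$}
Let $\varphi=\varphi_\pi^{\FS}$. Assume first that $\varphi$ is trivial on $\I_F^{r+}$. Then $\varphi(\I_F^r)$ is a finite abelian $p$-group.

Choose a finite Galois extension $L/F$ containing a tame splitting field of $G$, with $\varphi$ trivial on $\I_L$. The subfield fixed by $\I_F^r$ has all upper breaks less than $r$. So it lies in an adapted extension $E$, and then $\varphi(\I_E)=\varphi(\I_F^r)$. After an unramified enlargement of $E$, we may assume that $\varphi(W_E)$ centralizes $\varphi(\I_E)$, and that $B$ and $\theta$ exist as in \S\ref{ss:res}.

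The characters $\theta$ and $\rho_A$ agree on $B(E)\cap G(E)_{x\ge s}$. So the representation induced from $\theta$ contains a function supported on $B(E)G(E)_{x\ge s}$ that transforms by $\rho_A$. Let $\pi'$ be an irreducible quotient of the subrepresentation it generates. Then $\pi'$ contains $\rho_A$. Its parameter $\varphi'$ is that of $\theta$, so $\varphi'$ restricts to $\varphi_{x,X}$ on $\I_F^r$.

Every conjugation-invariant function $f$ on $(G^\vee)^{n-1}$ is given by some triple $(V,\alpha,\beta)$, with $\gamma_n=1$. So Proposition~\ref{prop:scalar}, applied to $\pi$ and to $\pi'$, gives
\begin{equation}\label{eq:same}
f(\varphi(\gamma_1),\dots,\varphi(\gamma_{n-1}))=f(\varphi'(\gamma_1),\dots,\varphi'(\gamma_{n-1}))\qquad(\gamma_i\in\Pi).
\end{equation}

Let $Q$ be the image of $\I_E$ under $(\varphi,\varphi')$. It is a finite abelian group of order prime to $\ell$. Its characters are trivial on $\I_E^{s+}$. They extend to $W_E$, since $W_E$ acts trivially on $Q$. By Lemma~\ref{lem:detect}, a character of $Q$ that kills the image of $\Pi$ also kills the image of $\I_E^s$. So the image of $\Pi$ in $Q$ contains that of $\I_E^s=\I_F^r$.

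Thus \eqref{eq:same} holds for all $\gamma_i\in\I_F^r$. The restrictions of $\varphi$ and $\varphi'$ to $\I_F^r$ have images of order prime to $\ell$, so they are completely reducible. Such homomorphisms are determined up to conjugacy by invariant functions \cite[Thm.~4.5]{BHKT}. Hence $\varphi|_{\I_F^r}$ is conjugate to $\varphi_{x,X}$.

It remains to remove our assumption. Suppose $r'=\rho(\varphi)>r$. Then $r'$ is rational, and $\varphi$ is nontrivial on $\I_F^{r'}$. But $\pi$ contains the type $(x,0)$ of depth $r'$. By the case just treated, $\varphi$ is trivial on $\I_F^{r'}$. This is a contradiction.

\subsection{Coefficients in $\bar\Q_\ell$}
Write $\pi$ as a subquotient of a representation parabolically induced from a supercuspidal $\sigma$. An unramified twist of $\sigma$ changes neither the parameter on inertia nor the restriction of the induced representation to $G(F)_{x\ge r}$. So we may twist to make $\sigma$ integral \cite[II.4.12]{Vig}. The induced representation then has a stable lattice.

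Since $G(F)_{x\ge r}$ is pro-$p$, the reduction of this lattice has an irreducible subquotient $\bar\pi$ containing the reduction of $\rho_X$. Excursion operators are defined over $\bar\Z_\ell$, and they act on the induced representation by scalars \cite[\S IX.7]{FS}. So on wild inertia, $\varphi^{\FS}_{\bar\pi}$ is the reduction of $\varphi_\pi^{\FS}$ up to conjugacy.

For a finite $p$-group, reduction is a bijection between conjugacy classes of homomorphisms to $G^\vee(\bar\Q_\ell)$ and to $G^\vee(\bar\F_\ell)$ \cite[Appendix~A]{DHKM}. The theorem for $\pi$ now follows from the theorem for $\bar\pi$. \qed

\section{Torsion primes}\label{sec:torsion}

We recall from \cite[\S4.2.1]{CDT} two criteria for $(x,X)$ to be nondegenerate. One is that the closure of the orbit of $X$ under the reductive quotient $G(F^u)_{x=0}$ does not contain $0$, where $F^u$ is the maximal unramified extension. The other concerns any lift $X_0$ of $X$: there is no tame extension $L$ and point $y$ of the building over $L$ with $X_0\in\fg^*(L)_{y>-r}$.

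\subsection{An integral Kostant slice}
Let $G$ be split and pinned over $\Z$. Grade $\fg=\bigoplus\fg(j)$ by height, and let $\fg^*(j)$ be dual to $\fg(-j)$. Let $\Psi\in\fg^*(1)$ take the value $1$ on each negative simple root vector.

\begin{lemma}\label{lem:kostant}
If $p$ is not a torsion prime for $G^\vee$, then for all $j\ge1$ the map $\fg(-j)\to\fg^*(1-j)$, $Z\mapsto\ad^*(Z)\Psi$, is injective modulo $p$.
\end{lemma}

\begin{proof}
For $j=1$ this says that the simple roots are independent in $X^*(T)/p$. For $j\ge2$ the map depends only on the root system, which we may assume irreducible.

In type $A$ use $\mathfrak{gl}_n$. For good $p$ in the other types, there is a nondegenerate invariant form. In these cases the claim is the injectivity of a regular nilpotent element on the negative part of the Lie algebra \cite[\S2]{Spr}. Two cases remain.

For $G_2$ with $p=3$, there is one root of each height $j=2,3,4,5$. It pairs with a root of height $j-1$ with structure constant $\pm1,\pm2,\pm1,\pm1$ respectively.

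For $B_n$ with $p=2$, put $\epsilon_0=0$ and $\epsilon_{-b}=-\epsilon_b$. The positive roots are $\gamma_{a,b}=\epsilon_a+\epsilon_b$ with $n\ge a>|b|$, of height $a+b$. Let $a+b\ge2$. The only roots obtained from $\gamma_{a,b-1}$ by adding a simple root are $\gamma_{a,b}$ and possibly $\gamma_{a+1,b-1}$. The roots $\gamma_{a,b}$ and $\gamma_{a,b-1}$ are not both short, so they pair with structure constant $\pm1$. Thus the matrix of the map has a triangular maximal minor with diagonal entries $\pm1$.
\end{proof}

\subsection{A proof of Theorem~\ref{thm:torsion}(1)}
Suppose $(x,X)$ is nondegenerate and $\bar X$ is unstable. Both conditions survive tame base change, so we may assume $G$ is split. By the first criterion, both then depend only on the root datum, on $x$ and $r$, and on the vector $\bar X$. So we may also assume that $F$ has characteristic zero.

Choose a regular semisimple lift $X_0\in\fg^*(F)_{x\ge-r}$. It kills the nilradical of a Borel subalgebra over $\bar F$. Extend that Borel subgroup to $\cG$ over $\cO_{\bar F}$, and let $Y\in\ft^*(\bar F)$ be the resulting conjugate of $X_0$. Since $\bar X$ is unstable, $\val Y\ge-r'$ for some rational $r'<r$.

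By Lemma~\ref{lem:kostant}, the image of $\bigoplus_{j\geq1}\fg(-j)$ in $\bigoplus_{j\le0}\fg^*(j)$ has a graded complement $\fs$ over $\Z_{(p)}$. In characteristic zero, $\Psi+\fs$ meets each regular orbit exactly once \cite{Ko63}. So $X_0$ is geometrically conjugate to an $F$-rational element $X_1=\Psi+\sum_j X_{1,j}$ of this slice.

Take $z\in\bar F$ of valuation $r'$. The element $\Psi+zY$ is integral. Conjugating by integral elements of the negative root groups, one degree at a time, moves it into $\Psi+\fs(\cO_{\bar F})$. By uniqueness the result is $\Psi+\sum_j z^{1-j}X_{1,j}$. Hence $\val X_{1,j}\ge(j-1)r'$.

Let $y$ be the point of the apartment at which $\fg^*(j)(\cO_F)$ has depth $-jr'$ for all $j$. Then $X_1\in\fg^*(F)_{y\ge-r'}$. The centralizer of $X_0$ is a torus, and tori have trivial $H^1$ over $F^u$. So $X_0$ and $X_1$ are conjugate over a finite unramified extension. This contradicts the second criterion. \qed

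\subsection{A proof of Theorem~\ref{thm:torsion}(2)}
Let $L$ be a standard Levi subgroup whose simple factors all have Coxeter number $h$. Call $\bar X\in\bar\fg^*$ \textbf{generic for $L$} if it is defined over $k$ and is supported on exactly the simple and lowest root spaces of the factors of $L$.

Choose a rational point $x$ at which the simple roots of $L$ take the value $1/h$ and no root of $G$ is an integer. A generic $\bar X$ comes from a type $(x,X)$ of depth $1/h$. The reductive quotient at $x$ is $T$, and the roots in the support of $\bar X$ satisfy a linear relation with positive coefficients. So $(x,X)$ is nondegenerate. It occurs in any irreducible quotient $\pi$ of the compact induction of $\rho_X$, and $\rho(\pi)=1/h$ \cite{MP}. It therefore suffices to find $L$ and an unstable generic $\bar X$.

\emph{Case 1: $X^*(T)/\Z\Delta$ has $p$-torsion.} There is a nontrivial relation $\sum n_i\alpha_i=0$ among the simple roots in $X^*(T)/p$. Let $L$ correspond to its support. On each component, $(n_i)$ is a null vector of the Cartan matrix modulo $p$ with no zero entry. By inspection of the Dynkin diagrams, the component has type $A_{p-1}$ and $n_j=jn_1$.

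For such a component, identify $\mathfrak{pgl}_p^*$ with $\mathfrak{sl}_p$. Choose a generic element with characteristic polynomial $z^p-n_1$. Its orbit closure contains the scalar matrix $n_1$, which equals $\sum_j jn_1\alpha_j$. Summing over the components gives a generic $\bar X$ whose orbit closure contains $\sum n_i\alpha_i=0$.

\emph{Case 2: $p$ is one of the primes listed in the Introduction.} There is a Levi subgroup $L$ of type $C_3$, $D_4$ or $G_2$ if $p=2$, of type $E_6$ or $F_4$ if $p=3$, and of type $E_8$ if $p=5$. Here $h=6$, $12$, $30$ respectively. In each case $p$ divides $h$, and $h$ is not a power of $p$. We may replace $G$ by the adjoint group of $L$.

Take $\bar X$ with all coefficients $1$, and lift it to $\Z$ in the obvious way. By \cite{Ko59}, the lift is conjugate in characteristic zero to an eigenvector $Y\in\ft^*$ of a Coxeter element, with eigenvalue a primitive $h$-th root of unity. As in the previous proof, $Y$ is integral over $\bar\Z_p$, and $\bar X$ is conjugate to a form that kills a nilradical and restricts to $\bar Y$ on $\ft$. We must show $\bar Y=0$.

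We claim that all the numbers $\langle Y,\alpha^\vee\rangle$ have the same $p$-adic valuation.
\begin{itemize}
\item For $D_4$, $E_6$ and $E_8$, they are proportional to the entries of the Perron--Frobenius vector of the Dynkin diagram, up to roots of unity. On an arm with $a$ nodes, counting the branch node, these entries are $\sin(j\pi/h)/\sin(a\pi/h)$ for $1\le j\le a$. We have $a\le2,3,5$ respectively. So $h/\gcd(h,j)$ is never a power of $p$, and the entries are $p$-adic units.
\item For $G_2$ and $F_4$, fold $D_4$ and $E_6$. This multiplies some of the values by $3$ and by $2$ respectively, which are units.
\item For $C_3$, the vector $Y$ is proportional to $(1,\zeta_3,\zeta_3^2)$. The values are roots of unity, possibly multiplied by $1-\zeta_3$.
\end{itemize}

Suppose $\bar Y\ne0$. Since $h$ is not a power of $p$, the Coxeter element does not fix $\bar Y$. So some coroot is nonzero on $\bar Y$, and by the claim all are. Then $\bar X$ is conjugate to $\bar Y$.

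Since $p\mid h$, the derivative of the height cocharacter acts on $\bar X$ by $-1$. Hence $\bar Y=\ad^*(H)\bar Y$ for some $H\in\bar\fg$. But $\ad^*(H)\bar Y$ vanishes on $\ft$. This contradicts $\bar Y\neq0$. \qed

\subsection{A proof of Corollary~\ref{cor:depth}}
For every rational $r>\rho(\pi)$, the representation $\pi$ contains a type $(x,0)$ of depth $r$. So Theorem~\ref{thm:main} gives $\rho(\varphi_\pi^{\FS})\le\rho(\pi)$. If $\rho(\pi)>0$, it also shows that equality holds exactly when $\varphi_\pi^{\res}$ is nontrivial. Now apply the main theorem of \cite{CDT} when $\rho(\pi)\in\Z_{(p)}$, and Theorem~\ref{thm:torsion} for the remaining assertions. \qed

\end{document}
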